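\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tl}{\mathrm{tl}}
\newcommand{\SL}{\mathrm{SL}}

\begin{document}

\title{On CAT(0) lengths on higher rank lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that whenever a cocompact lattice in a simple group of higher rank acts by isometries on a CAT(0) space, its displacement function is asymptotic to a multiple of the standard one. If the space is complete, and proper or finite-dimensional, the action is proper unless it fixes a point, possibly at infinity.
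\end{abstract}

\section{Introduction}

By a \textit{length} on a group $\Gamma$ we mean a function $\ell:\Gamma\to\R_+$ with
\begin{itemize}
\item $\ell(\gamma\gamma')\le\ell(\gamma)+\ell(\gamma')$ for all $\gamma,\gamma'$;
\item $\ell(\gamma^{-1})=\ell(\gamma)$ for all $\gamma$.
\end{itemize}
An isometric action on a metric space $Y$ and a point $y\in Y$ give the length $\gamma\mapsto d(y,\gamma y)$. Cornulier \cite{Cor} proved that on a simple algebraic group over a local field, a locally bounded length is bounded or proper. This fails for lattices (see Section \ref{discussion}). We show that a strong form of rigidity comes back under the following weak curvature condition.

\begin{defn}\label{def:quad}
A length $\ell$ is \textit{quadratic} if for every $\eps>0$ there is $C_\eps$ such that for all $\gamma_1,\dots,\gamma_4\in\Gamma$, the numbers $\ell_{ij}=\ell(\gamma_i^{-1}\gamma_j)$ satisfy
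\begin{equation}\label{eq:quad}
\ell_{13}^2+\ell_{24}^2\le(1+\eps)\left(\ell_{12}^2+\ell_{23}^2+\ell_{34}^2+\ell_{41}^2\right)+C_\eps.
\end{equation}
\end{defn}

Every length coming from an action on a CAT(0) space is quadratic.

In the whole paper, $\K$ is a local field of characteristic zero, and $G$ is the group of $\K$-points of a simply connected $\K$-simple algebraic group of $\K$-rank $r\ge 2$. We denote by $X$ its symmetric space or Bruhat--Tits building, fix $o\in X$, and write $|g|=d(o,go)$. Finally, $\Gamma$ is a cocompact lattice in $G$. Cocompactness is automatic when $\K$ is non-Archimedean, and for $\K=\R$ one may equally take for $G$ any connected simple Lie group with finite center and rank at least two.

Here is our main theorem.

\begin{thm}\label{main}
For every quadratic length $\ell$ on $\Gamma$ there is a constant $c\ge 0$ such that
$$\ell(\gamma)=c\,|\gamma|+o(|\gamma|)\qquad\text{as }\gamma\to\infty\text{ in }\Gamma.$$
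\end{thm}

So a quadratic length is sublinear or proper, and in the second case it is determined to first order by one number. Write $\tl_Y(\gamma)=\inf_{y\in Y}d(y,\gamma y)$ for the translation length.

\begin{cor}\label{cor:spectrum}
Let $\Gamma$ act by isometries on any CAT(0) space $Y$. There is $c\ge 0$ such that
$$\tl_Y(\gamma)=c\,\tl_X(\gamma)\qquad\text{for all }\gamma\in\Gamma.$$
If a single element has positive translation length on $Y$, then the orbit maps $\Gamma\to Y$ are quasi-isometric embeddings, and in particular the action is metrically proper.
\end{cor}

For example, $\Gamma$ is undistorted in every group that contains it and acts properly and cocompactly on a CAT(0) space.

These are superrigidity statements. For targets attached to algebraic groups they follow from Margulis' theorem \cite{Ma}. Harmonic maps give more precise results for Riemannian targets \cite{MSY,JY}, and they also apply to Euclidean buildings \cite{GS} and, for $p$-adic lattices, to spaces whose tangent cones are close enough to Euclidean ones \cite{IN}. Gromov-hyperbolic targets were treated by Haettel \cite{Ha}. For general CAT(0) targets, superrigidity is known for irreducible lattices in \textit{products} \cite{Mo,GKM}, and for some non-uniform lattices, such as $\SL_n(\Z)$, acting on suitable proper spaces \cite{CM}. These last proofs rely on commuting factors of the ambient group or on unipotent elements of the lattice, and here there are none. As far as we know, Corollary \ref{cor:spectrum} is new even for proper CAT(0) spaces.

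Under a finiteness assumption on $Y$, a theorem of Izeki \cite{Iz} describes the case $c=0$, and we get an analogue for lattices of Cornulier's alternative. Dimension always means Kleiner's geometric dimension \cite{Kl}. A space has \textit{finite telescopic dimension} if its asymptotic cones have bounded dimension \cite{CL}; finite-dimensional CAT(0) spaces have this property.

\begin{thm}\label{alternative}
Let $\Gamma$ act by isometries on a complete CAT(0) space $Y$ which is proper or has finite telescopic dimension. Then $\Gamma$ fixes a point of $Y\cup\partial Y$, or $c>0$ and the action is metrically proper.
\end{thm}

\begin{thm}\label{dimension}
Every isometric action of $\Gamma$ on a complete CAT(0) space $Y$ with $\dim Y<\dim X$ has a fixed point in $Y$.
\end{thm}

The action on $X$ shows that this bound is optimal. Farb \cite{Fa} asked for a fixed point on CAT(0) cell complexes of dimension less than the rank, and this was recently proved, for all lattices, by Bader, Bader, Bader and Sauer \cite{BBBS}. For cocompact lattices in $\SL_n(\R)$, Theorem \ref{dimension} replaces their threshold $n-1$ by $n(n+1)/2-1$, and it needs no cell structure.

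The proof of Theorem \ref{main} uses neither harmonic maps nor arithmeticity. Condition (\ref{eq:quad}) implies that the growth rate of $\ell$ along a \textit{random} flat is a Euclidean norm. The difficulty is to pass from random flats to all of them.

The first step, which is the new one, rules out shortcuts. A long singular geodesic can be pushed sideways inside its parallel set. By a spectral gap, a push of size comparable to $R$ makes it typical, even if it was chosen to pass through a prescribed segment of length $R$. By Pythagoras' theorem, going back from the ends of the new geodesic to this segment costs almost nothing. So a shortcut along the segment would shorten a typical geodesic.

The second step gives the upper bound. It averages invariant measures along root groups, an idea borrowed from Brown, Fisher and Hurtado \cite{BFH}. The first step is what makes the averaging give an exact constant.

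\begin{rem}
We do not obtain an equivariant homothetic embedding of $X$ into $Y$, and we do not know whether one exists whenever $c>0$ and $Y$ is proper and $\Gamma$ fixes no point of $\partial Y$. We also do not treat non-uniform lattices.
\end{rem}

\section{Discussion on quadratic lengths}\label{discussion}

We collect some remarks on the hypotheses and on the conclusion.

\begin{enumerate}
\item\label{it:stable} (Examples) In a CAT(0) space, (\ref{eq:quad}) holds with $\eps=C_\eps=0$; see \cite{BN}. Condition (\ref{eq:quad}) survives changing the $\ell_{ij}$ by bounded amounts, because $(t+C)^2\le(1+\eps)t^2+(1+\eps^{-1})C^2$. Four points of a Gromov-hyperbolic space embed in a tree up to a bounded error, so actions on such spaces also give quadratic lengths.

\item (Isogenies) If $Z$ is a finite central subgroup of $\Gamma$, then $\min_{z\in Z}\ell(\gamma z)$ is a length on $\Gamma/Z$ at bounded distance from $\ell$. Likewise, a complete CAT(0) $\Gamma$-space can be replaced by the non-empty convex set of $Z$-fixed points. This is why the center of $G$ plays no role.

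\item (The hypotheses are needed) Invariant Finsler metrics on a symmetric space of higher rank give lengths which are not asymptotic to any multiple of $|\cdot|$. In rank one, a small perturbation of the metric of a closed locally symmetric manifold remains negatively curved, and can change the length of one closed geodesic but not of another.

\item (Sublinear does not mean bounded) Here is a CAT(0) length on $\Gamma$ that is neither bounded nor proper. It is modelled on the cones over expanders studied by Kondo \cite{Ko}. By residual finiteness, we can choose inductively a decreasing sequence of finite index normal subgroups $\Gamma_n$ and elements $1\neq\gamma_n\in\Gamma_n$, so that each non-trivial element of $\Gamma_n$ moves each point of $X$ by at least $2R_n$, where $R_n=4^n(1+\sum_{j<n}|\gamma_j|)$. After multiplying distances by $\pi/R_n$, the quotient $\Gamma_n\backslash X$ is CAT(1) \cite[II.4.16]{BH}, so the Euclidean cone over it is CAT(0). Let $\ell_n$ be the displacement of the point lying over $o$ at distance $n$ from the apex. Then $\ell_n$ vanishes on $\Gamma_n$, we have $\ell_n(\gamma)\le\pi n|\gamma|/R_n$, and $\ell_n(\gamma)\ge n$ when $R_n/2\le|\gamma|\le R_n$. The action on the $\ell^2$-product of the pointed cones has length $(\sum\ell_n^2)^{1/2}$. It is unbounded on $\Gamma$ but bounded on the infinite set $\{\gamma_n\}$. In particular, the error term in Theorem \ref{main} cannot be made bounded.
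\end{enumerate}

\section{Elementary results on drifts}

From here to the end of Section \ref{lattices}, a quadratic length $\ell$ on $\Gamma$ is fixed. The letter $C$ stands for constants whose value may change from line to line.

Let $T$ be a maximal split torus of $G$, let $\Lambda\simeq\Z^r$ be its group of cocharacters, and let $\fa=\Lambda\otimes\R$. Fix $\varpi\in\K$ of absolute value greater than $1$, and put
$$a_\lambda=\lambda(\varpi)\quad(\lambda\in\Lambda),\qquad A=\{a_\lambda:\lambda\in\Lambda\}.$$
Moving $o$ changes $|\cdot|$ by a bounded amount, so we can take $o$ in the flat which $A$ translates. Then $|a_\lambda|=\|\lambda\|$ for a Euclidean norm on $\fa$. This norm is invariant under the Weyl group $W$, which acts irreducibly on $\fa$. The kernels of the roots are called \textit{walls}, and a non-zero vector lying in a wall is called \textit{singular}.

For $0\neq\xi\in\Lambda$, let $L_\xi$ be the centralizer of $a_\xi$. Let $U_\xi$ be the unipotent subgroup whose Lie algebra is the sum of the root spaces $\mathfrak g_\alpha$ with $\alpha(\xi)<0$. It is normalized by $L_\xi$ and contracted by $u\mapsto a_\xi ua_\xi^{-1}$. The product map identifies $U_{-\xi}\times L_\xi\times U_\xi$ with an open subset of $G$, and on compact sets the product of the Haar measures agrees with the Haar measure of $G$ up to a bounded factor. By the Cartan decomposition, $G=\Theta A\Theta$ for a compact set $\Theta$, and similarly $L_\xi=\Theta_\xi A\Theta_\xi$ for a compact set $\Theta_\xi\subset L_\xi$.

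The group $G$ acts on the right on the compact space $\Omega=\Gamma\backslash G$, preserving a probability measure $m$. By the Howe--Moore theorem \cite{HM}, every $a_\lambda\neq1$ is mixing for $m$. All measures on $\Omega$ below are probability measures.

\begin{lem}\label{extension}
There is a continuous symmetric function $D:G\times G\to\R_+$, invariant under left translation by $\Gamma$, which satisfies the triangle inequality, the inequalities (\ref{eq:quad}) with $D(g_i,g_j)$ in place of $\ell_{ij}$, and
$$D(g,h)\le C(1+|g^{-1}h|),\qquad |D(1,\gamma)-\ell(\gamma)|\le C\qquad(g,h\in G,\ \gamma\in\Gamma).$$
\end{lem}
\begin{proof}
Take $\chi\ge0$ continuous and compactly supported, with $\sum_\gamma\chi(\gamma^{-1}g)=1$ for all $g$, and set
$$D(g,h)=\sum_{\gamma,\gamma'}\chi(\gamma^{-1}g)\,\chi(\gamma'^{-1}h)\,\ell(\gamma^{-1}\gamma').$$
The triangle inequality is inherited from $\ell$. Each $\ell(\gamma^{-1}\gamma')$ occurring with non-zero weight is within $C$ of $D(g,h)$. The remaining assertions follow from this, from item \ref{it:stable} of Section \ref{discussion}, and from the bound $\ell(\gamma)\le C(1+|\gamma|)$, which holds because $|\cdot|$ is quasi-isometric to a word length on $\Gamma$.
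\end{proof}

For $x=\Gamma g\in\Omega$ and $h\in G$, we put $\sigma(x,h)=D(g,gh)$. Thus
\begin{gather}
\sigma(x,hh')\le\sigma(x,h)+\sigma(xh,h'),\qquad\sigma(xh,h^{-1})=\sigma(x,h),\label{eq:subadd}\\
|\sigma(x,h_1hh_2)-\sigma(xh_1,h)|\le C(1+|h_1|+|h_2|).\label{eq:lip}
\end{gather}
If $\mu$ is an $a_\lambda$-invariant measure, the $L^2(\mu)$-norms of the functions $\sigma(\cdot,a_{n\lambda})$ form a subadditive sequence. So we can define the squared drift
$$q_\mu(\lambda)=\lim_{n\to\infty}\frac1{n^2}\int\sigma(x,a_{n\lambda})^2\,d\mu(x)=\inf_{n\ge1}\frac1{n^2}\int\sigma(x,a_{n\lambda})^2\,d\mu(x).$$

\begin{lem}\label{form}
If $\mu$ is $A$-invariant, then $q_\mu$ extends to a non-negative quadratic form on $\fa$.
\end{lem}
\begin{proof}
By (\ref{eq:subadd}), the function $\sqrt{q_\mu}$ is symmetric, homogeneous and subadditive on $\Lambda$, so it extends to a seminorm on $\fa$. Apply (\ref{eq:quad}) to the points $g$, $ga_{n\lambda}$, $ga_{n\lambda+n\lambda'}$, $ga_{n\lambda'}$, integrate against $\mu$, divide by $n^2$, and let $n\to\infty$ and then $\eps\to0$. We get
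$$q_\mu(\lambda+\lambda')+q_\mu(\lambda-\lambda')\le2q_\mu(\lambda)+2q_\mu(\lambda').$$
The same inequality for the pair $(\lambda+\lambda',\lambda-\lambda')$ is the opposite one. So the parallelogram law holds.
\end{proof}

\begin{lem}\label{stable}
Let $\Phi:\Lambda\to\R_+$ be subadditive, and suppose $\lim_n\Phi(n\lambda)/n\le c\|\lambda\|$ for every $\lambda$. Then $\Phi(\lambda)\le c\|\lambda\|+o(\|\lambda\|)$.
\end{lem}
\begin{proof}
Choose finitely many $\lambda_i$ whose directions are $\eps$-dense and which satisfy $\Phi(\lambda_i)\le(c+\eps)\|\lambda_i\|$. Every large $\lambda$ can be written $n\lambda_i+\lambda'$ with $n\|\lambda_i\|\le\|\lambda\|$ and $\|\lambda'\|\le2\eps\|\lambda\|$, and $\Phi(\lambda')\le C(1+\|\lambda'\|)$.
\end{proof}

We can now define the constant of Theorem \ref{main}.

\begin{lem}\label{haar}
There is $c\ge0$ such that $q_m=c^2\|\cdot\|^2$. Moreover
$$c\|\lambda\|\le\int\sigma(x,a_\lambda)\,dm(x)\le c\|\lambda\|+o(\|\lambda\|).$$
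\end{lem}
\begin{proof}
The normalizer of $T$ preserves $m$, so by (\ref{eq:lip}) the form $q_m$ is $W$-invariant. By irreducibility it is a multiple of $\|\cdot\|^2$. For $\lambda\neq0$, Kingman's theorem and ergodicity show that the uniformly bounded functions $\sigma(\cdot,a_{n\lambda})/n$ converge almost everywhere to a constant, which must be $c\|\lambda\|$. The two inequalities now follow from the subadditivity of $\lambda\mapsto\int\sigma(x,a_\lambda)\,dm(x)$ and from Lemma \ref{stable}.
\end{proof}

\begin{lem}\label{average}
Let $0\neq\lambda\in\Lambda$, let $V$ be a subgroup of $G$, and let $Q$ be a solvable subgroup of $L_\lambda$ normalizing $V$. For every measure $\mu$ invariant under $a_\lambda$ and $V$, there is a measure $\mu'$ invariant under $a_\lambda$, $V$ and $Q$, with $q_{\mu'}(\lambda)\ge q_\mu(\lambda)$.
\end{lem}
\begin{proof}
Consider the measures $\mu'$ invariant under $a_\lambda$ and $V$ such that $q_{\mu'}(\lambda)\ge q_\mu(\lambda)$. They form a non-empty compact convex set, because $q_{\mu'}(\lambda)$ is an infimum of continuous affine functions of $\mu'$. By (\ref{eq:lip}), translating $\mu'$ by an element which commutes with $a_\lambda$ does not change $q_{\mu'}(\lambda)$. So $Q$ preserves this set, and has a fixed point in it by amenability.
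\end{proof}

\section{Lengths on lattices}\label{lattices}

This section contains the proof of Theorem \ref{main}.

\subsection{Lengths of random segments}

For each $0\neq\xi\in\Lambda$ we fix a compact neighborhood $B_\xi$ of $1$ in $U_\xi$. We write $du$ for Haar measure on $B_\xi$, normalized to have mass one. The next lemma is classical (see \cite{Ve}); we recall Margulis' thickening argument.

\begin{lem}\label{equi}
The only $U_\xi$-invariant measure on $\Omega$ is $m$. Moreover, let $x_i\in\Omega$, and let $h_i\in L_\xi$ satisfy $h_iuh_i^{-1}\to1$ for every $u\in U_\xi$. Then the image of $du$ under $u\mapsto x_iuh_i$ converges weakly to $m$.
\end{lem}
\begin{proof}
Let $\phi$ be a continuous function on $\Omega$, and let $v$ be uniformly distributed in a small neighborhood of $1$ in $L_\xi U_{-\xi}$. The elements $a_{-n\xi}va_{n\xi}$, $n\ge0$, remain small, so $\phi(xua_{n\xi})$ is uniformly close to $\phi(xuva_{n\xi})$. The law of $xuv$ has a density with respect to $m$, and these densities form a compact subset of $L^2(m)$ as $x$ varies. By mixing,
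$$\int_{B_\xi}\phi(xua_{n\xi})\,du\longrightarrow\int\phi\,dm\qquad\text{uniformly in }x.$$
If $\mu$ is $U_\xi$-invariant, then $\int\phi\,d\mu=\iint\phi(xa_{-n\xi}ua_{n\xi})\,du\,d\mu(x)$ for all $n$, whence $\mu=m$.

For the second assertion, fix $u_0\in U_\xi$ and write $x_iuh_iu_0=x_iu(h_iu_0h_i^{-1})h_i$. The measure $du$ is almost invariant in total variation under small translations. So every limit measure is $U_\xi$-invariant.
\end{proof}

\begin{lem}\label{random}
For $0\neq\xi\in\Lambda$ there is $\eta>0$ such that, as $n\to\infty$,
$$\int_{B_\xi}\sigma(xu,a_{n\xi}l)\,du\le c\,|a_{n\xi}l|+o(n),$$
uniformly in $x\in\Omega$ and in $l\in L_\xi$ with $|l|\le\eta n$.
\end{lem}
\begin{proof}
By the Cartan decomposition of $L_\xi$, we have $a_{n\xi}l=\theta a_\beta\theta'$ with $\theta,\theta'\in\Theta_\xi$ and $\|\beta-n\xi\|\le\eta n+C$. Also $\|\beta\|\le|a_{n\xi}l|+C$. If $\eta$ is small enough, there is $\delta>0$ such that, for large $n$,
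\begin{equation}\label{eq:cone}
\alpha(\beta)\le-\delta\|\beta\|\qquad\text{for every root $\alpha$ with }\alpha(\xi)<0.
\end{equation}

Fix $\eps>0$ and a large number $P$. Divide the segment $[0,\beta]$ into equal pieces of length between $P$ and $2P$, and move the division points to nearby points $0=\beta_0,\dots,\beta_J=\beta$ of $\Lambda$. The steps $\kappa_j=\beta_{j+1}-\beta_j$ belong to a finite set depending only on $P$. If $P$ is large enough, then $\sum\|\kappa_j\|\le(1+\eps)\|\beta\|$, and by Lemma \ref{haar} we have $\int\sigma(\cdot,a_{\kappa_j})\,dm\le(c+\eps)\|\kappa_j\|$. By (\ref{eq:subadd}) and (\ref{eq:lip}),
$$\sigma(xu,a_{n\xi}l)\le C+\sum_j\sigma(xu\theta a_{\beta_j},a_{\kappa_j}).$$
By (\ref{eq:cone}), conjugation by $\theta a_{\beta_j}$ contracts $U_\xi$ more and more as $j\to\infty$, uniformly in $\theta$ and $\beta$. So by Lemma \ref{equi} there is $j_0$, independent of $x$, $l$ and $n$, such that for $j\ge j_0$ the $j$th term has integral at most $(c+2\eps)\|\kappa_j\|$. The first $j_0$ terms are bounded independently of $n$. Since $\|\beta\|\le Cn$ and $\eps$ is arbitrary, the lemma follows.
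\end{proof}

\subsection{Parallel sets}

Let $0\neq\xi\in\Lambda$. The union of the axes of $a_\xi$ in $X$ contains $o$ and splits as a product $\R\times Z$, on which $a_\xi$ acts by translating the first factor. The centralizer $L_\xi$ preserves this product and acts on $\R$ through a homomorphism $\tau:L_\xi\to\R$ \cite[II.6.8]{BH}. We have $\tau(a_\lambda)=\langle\lambda,\xi\rangle/\|\xi\|$. By Pythagoras' theorem, $|a_{\pm n\xi}l|^2=n^2\|\xi\|^2\pm2n\|\xi\|\tau(l)+|l|^2$, and therefore
\begin{equation}\label{eq:pyth}
|a_{\pm n\xi}l|\le n\|\xi\|\pm\tau(l)+\frac{|l|^2}{2n\|\xi\|}\qquad(l\in L_\xi,\ n\ge1).
\end{equation}

Let $\pi$ be the representation of $G$ on the space $L^2_0(m)$ of functions with integral zero.

\begin{lem}\label{gap}
If $\xi$ is singular, there is a finitely supported symmetric probability measure $\nu$ on $\ker\tau$ with $\|\pi(\nu)\|\le1/2$.
\end{lem}
\begin{proof}
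Some root vanishes on $\xi$, so there is an algebraic homomorphism $\SL_2(\K)\to L_\xi$ with finite kernel. Its image lies in $\ker\tau$, since $\SL_2(\K)$ is perfect. Hence $\ker\tau$ contains a discrete free group $F$ of rank two.

As $r\ge2$, there is $\delta>0$ such that the coefficients of $\pi$ on a dense subspace are $O(e^{-\delta|g|})$ \cite{Cow,Oh}. The number of $s\in F$ with $|s|\le R$ grows at most exponentially. So some tensor power of $\pi|_F$ has square-summable coefficients on a dense subspace, and embeds in a multiple of the regular representation of $F$. Since $F$ is not amenable, $\pi|_F$ has no almost invariant vectors. We take for $\nu$ a large convolution power of the lazy simple random walk on $F$.
\end{proof}

\subsection{There are no shortcuts}

The following is the key step. The estimate holds for \textit{every} point of $\Omega$.

\begin{prop}\label{lower}
Let $\xi\in\Lambda$ be singular. Then, as $\lambda\to\infty$ in $\Lambda$,
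$$\sigma(x,a_\lambda)\ge c\,\frac{\langle\lambda,\xi\rangle}{\|\xi\|}-o(\|\lambda\|)\qquad\text{uniformly in }x\in\Omega.$$
\end{prop}
\begin{proof}
A $W$-conjugate of $\xi$ which maximizes the scalar product with $\lambda$ is not strictly separated from $\lambda$ by any wall. As $W$ is finite, we can therefore assume that $\alpha(\lambda)\alpha(\xi)\ge0$ for all roots $\alpha$. Then conjugation by $a_\lambda$ does not expand $U_\xi$, and conjugation by $a_\lambda^{-1}$ does not expand $U_{-\xi}$.

Write $x=\Gamma g$ and $R=\|\lambda\|\ge1$. Fix a large number $M$ and let $n=\lceil MR\rceil$. The constants $C$ and $C_1$ below do not depend on $g$, $\lambda$ or $M$. The terms $o(R)$ may depend on $M$, but they are uniform in $g$ and $\lambda$.

\smallskip\noindent\textit{A random copy of the segment.} Fix a compact neighborhood $B$ of $1$ in $L_\xi$. Choose, independently and uniformly for Haar measure,
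$$u^-\in B_{-\xi},\qquad l\in B\cap a_\lambda Ba_\lambda^{-1},\qquad u^+\in B_\xi,$$
and put
$$u'=a_\lambda u^+a_\lambda^{-1},\qquad w=g\,u^-\,l\,u'.$$
The elements $u'$, $g^{-1}w$ and
$$(ga_\lambda)^{-1}wa_\lambda=(a_\lambda^{-1}u^-a_\lambda)(a_\lambda^{-1}la_\lambda)u^+$$
stay in a fixed compact set. The sets $B\cap a_\lambda Ba_\lambda^{-1}$ and $a_\lambda B_\xi a_\lambda^{-1}$, in which $l$ and $u'$ are uniformly distributed, have Haar measure at least $e^{-CR}$. Hence the law of $\Gamma w$ has a density with respect to $m$ which is at most $e^{C_1R}$, for some $C_1>0$.

\smallskip\noindent\textit{A long parallel segment.} Let $\nu$ be given by Lemma \ref{gap}, let $k=\lceil3C_1R\rceil$, and choose $s$ with law $\nu^{*k}$, independently of the previous choices. Then $s\in L_\xi$, $\tau(s)=0$ and $|s|\le CR$. Put
$$z^\pm=w\,a_{\pm n\xi}\,s.$$
Since $s$ commutes with $a_\xi$, we have $z^+=z^-a_{2n\xi}$. The density $\varphi$ of the law of $\Gamma z^-$ satisfies $\|\varphi-1\|_2\le2^{-k}e^{C_1R}$, which tends to $0$ as $R\to\infty$. As $\sigma(\cdot,a_{2n\xi})\le Cn$, Lemma \ref{haar} gives
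\begin{equation}\label{eq:long}
\E\,D(z^-,z^+)=\int\sigma(\cdot,a_{2n\xi})\,\varphi\,dm\ge2cn\|\xi\|-o(R).
\end{equation}

\smallskip\noindent\textit{The two ends.} We have $z^+=(gu^-la_\lambda)\,u^+\,a_{n\xi}(a_\lambda^{-1}s)$ and $wa_\lambda=(gu^-la_\lambda)\,u^+$. Condition on $(u^-,l,s)$ and integrate over $u^+$. Since $|a_\lambda^{-1}s|\le CR$, Lemma \ref{random} applies when $M$ is large. Together with (\ref{eq:pyth}) it gives
\begin{equation}\label{eq:plus}
\E\,D(wa_\lambda,z^+)\le c\left(n\|\xi\|-\frac{\langle\lambda,\xi\rangle}{\|\xi\|}\right)+\frac{CR}{M}+o(R).
\end{equation}
At the other end, we write
$$z^-=gu^-\cdot a_{-n\xi}(ls)\cdot e,\qquad e=s^{-1}a_{n\xi}\,u'\,a_{-n\xi}\,s.$$
On the Lie algebra of $U_\xi$, conjugation by $a_{n\xi}$ contracts by a factor at least $|\varpi|^n$, while conjugation by $s^{-1}$ expands by at most $e^{CR}$. So $e$ stays in a fixed compact set when $M$ is large. Condition on $(l,u^+,s)$ and integrate over $u^-$. As $|ls|\le CR$ and $|\tau(ls)|\le C$, Lemma \ref{random} for $-\xi$, (\ref{eq:lip}) and (\ref{eq:pyth}) give
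\begin{equation}\label{eq:minus}
\E\,D(gu^-,z^-)\le cn\|\xi\|+\frac{CR}{M}+o(R).
\end{equation}

\smallskip\noindent\textit{Conclusion.} Both $D(gu^-,g)$ and $D(ga_\lambda,wa_\lambda)$ are bounded, so
$$D(z^-,z^+)\le D(z^-,gu^-)+D(g,ga_\lambda)+D(wa_\lambda,z^+)+C.$$
Take expectations and insert (\ref{eq:long}), (\ref{eq:plus}) and (\ref{eq:minus}). The terms $cn\|\xi\|$ cancel, and we are left with
$$\sigma(x,a_\lambda)\ge c\,\frac{\langle\lambda,\xi\rangle}{\|\xi\|}-\frac{CR}{M}-o(R).$$
Since $M$ can be taken arbitrarily large, this proves the proposition.
\end{proof}

\subsection{Invariant measures}

\begin{lem}\label{wall}
Let $\mu$ be $A$-invariant, and suppose that $q_\mu\le c^2\|\cdot\|^2$ on two distinct walls. Then $q_\mu=c^2\|\cdot\|^2$.
\end{lem}
\begin{proof}
Let $0\neq\xi\in\Lambda$ lie in one of the two walls. By Proposition \ref{lower}, applied to $\xi$ and to $-\xi$, the quadratic form
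$$\lambda\longmapsto q_\mu(\lambda)-c^2\langle\lambda,\xi\rangle^2/\|\xi\|^2$$
is non-negative. By assumption it vanishes at $\xi$, so $\xi$ belongs to its kernel. Equivalently, $\xi$ belongs to the kernel of the bilinear form associated with $q_\mu-c^2\|\cdot\|^2$. These vectors $\xi$ span $\fa$.
\end{proof}

\begin{prop}\label{measures}
Every $A$-invariant measure $\mu$ on $\Omega$ satisfies $q_\mu=c^2\|\cdot\|^2$.
\end{prop}
\begin{proof}
For two Weyl chambers $\fc,\fc'$, let $V(\fc,\fc')$ be the unipotent subgroup corresponding to the roots which are negative on both. We show, by induction on the gallery distance $d$ from $\fc$ to $\fc'$, that the conclusion holds for every $\mu$ invariant under $A$ and $V=V(\fc,\fc')$. This is enough, as $V(\fc,-\fc)$ is trivial.

Suppose $d\le1$. Since $r\ge2$, the closures of $\fc$ and $\fc'$ share a non-zero $\xi\in\Lambda$. Then $V$ contains $U_\xi$, so $\mu=m$ by Lemma \ref{equi}.

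Suppose $d\ge2$, and let $\fc=\fc_0,\dots,\fc_d=\fc'$ be a minimal gallery. Let $H$ be the wall between $\fc_0$ and $\fc_1$. Let $U$ be the root group corresponding to the roots which vanish on $H$ and are negative on $\fc_1$. A minimal gallery crosses each wall at most once. Hence the roots which are negative on $\fc_1$ and $\fc'$ are exactly those of $V$ and those of $U$. The roots of $V$ are those among them which are negative on the common face of $\fc_0$ and $\fc_1$. It follows that $U$ normalizes $V$ and that $V(\fc_1,\fc')=UV$.

Let $0\neq\lambda\in H\cap\Lambda$. The solvable group $Q=AU$ is contained in $L_\lambda$ and normalizes $V$. By Lemma \ref{average}, there is a measure $\mu'$ invariant under $A$ and $V(\fc_1,\fc')$ such that $q_\mu(\lambda)\le q_{\mu'}(\lambda)$. By induction, $q_{\mu'}(\lambda)=c^2\|\lambda\|^2$. So $q_\mu\le c^2\|\cdot\|^2$ on $H$.

Exchanging $\fc$ and $\fc'$, we get the same inequality on the wall between $\fc_{d-1}$ and $\fc_d$. As $d\ge2$, this wall is distinct from $H$, and Lemma \ref{wall} applies.
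\end{proof}

\subsection{General case}

We first prove that
\begin{equation}\label{eq:upper}
\sigma(x,a_\lambda)\le c\|\lambda\|+o(\|\lambda\|)\qquad\text{uniformly in }x.
\end{equation}
The function $\Phi(\lambda)=\max_x\sigma(x,a_\lambda)$ is subadditive. Fix $\lambda\neq0$ and let $t=\lim\Phi(n\lambda)/n$. Choose $x_n$ with $\sigma(x_n,a_{n\lambda})=\Phi(n\lambda)$, and let $\mu$ be a limit point of the measures $\frac1n\sum_{j<n}\delta_{x_na_{j\lambda}}$. It is $a_\lambda$-invariant. For fixed $k$, cut the orbit segment into blocks of length $k$ and average over the $k$ possible offsets. This gives
$$\Phi(n\lambda)\le\frac1k\sum_{j<n}\sigma(x_na_{j\lambda},a_{k\lambda})+O(1)\qquad(n\to\infty).$$
So $\int\sigma(\cdot,a_{k\lambda})\,d\mu\ge kt$ for every $k$, and $q_\mu(\lambda)\ge t^2$. By Lemma \ref{average} with $V=1$ and $Q=A$, and by Proposition \ref{measures}, we get $t\le c\|\lambda\|$. Now (\ref{eq:upper}) follows from Lemma \ref{stable}.

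Next we prove that
\begin{equation}\label{eq:lower}
\sigma(x,a_\lambda)\ge c\|\lambda\|-o(\|\lambda\|)\qquad\text{uniformly in }x.
\end{equation}
For singular $\lambda$, this follows from Proposition \ref{lower}, applied to finitely many $\xi$ whose directions are $\eps$-dense in the walls.

In general, put $R=\|\lambda\|$. Two distinct walls span $\fa$. So, after changing $\lambda$ by a bounded vector, we can write $\lambda=\lambda_1+\lambda_2$, where each $\lambda_i\in\Lambda$ lies in a wall and $\|\lambda_i\|\le CR$. Write $x=\Gamma g$, and consider the quadrilateral with successive vertices
$$g,\qquad ga_{\lambda_1+\lambda_2},\qquad ga_{2\lambda_1},\qquad ga_{\lambda_1-\lambda_2}.$$
Its diagonals are given by $2\lambda_1$ and $-2\lambda_2$, which lie in walls. By (\ref{eq:quad}) and the singular case, the sum of the squares of its four sides, measured with $D$, is at least
$$4c^2\left(\|\lambda_1\|^2+\|\lambda_2\|^2\right)-o(R^2)=2c^2\left(\|\lambda_1+\lambda_2\|^2+\|\lambda_1-\lambda_2\|^2\right)-o(R^2).$$
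Bounding the last three sides by (\ref{eq:upper}), we obtain $\sigma(x,a_\lambda)^2\ge c^2R^2-o(R^2)$. This is (\ref{eq:lower}).

Finally, write $\gamma\in\Gamma$ as $\theta a_\lambda\theta'$ with $\theta,\theta'\in\Theta$. Then $|\gamma|=\|\lambda\|+O(1)$, and $\ell(\gamma)=\sigma(\Gamma\theta,a_\lambda)+O(1)$ by Lemma \ref{extension} and (\ref{eq:lip}). So (\ref{eq:upper}) and (\ref{eq:lower}) prove Theorem \ref{main}.\qed

\section{Actions on CAT(0) spaces}

\begin{proof}[Proof of Corollary \ref{cor:spectrum}]
Apply Theorem \ref{main} to $\ell(\gamma)=d(y,\gamma y)$. In a CAT(0) space, $\tl_Y(\gamma)=\lim d(y,\gamma^ny)/n$ \cite[II.6.6]{BH}. For every $\eps>0$ we have
$$\bigl|\,\ell(\gamma^n)-c|\gamma^n|\,\bigr|\le\eps n|\gamma|+C_\eps,$$
whence $\tl_Y(\gamma)=c\,\tl_X(\gamma)$. If some $\tl_Y(\gamma)$ is positive, then $c>0$. In this case $\ell$ is quasi-isometric to $|\cdot|$, and hence to the word length.
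\end{proof}

We use the following form of Izeki's theorem \cite{Iz}. Let a finitely generated group act by isometries on a complete CAT(0) space $Y$ which is proper or has finite telescopic dimension. If the image of a simple random walk has zero rate of escape in $Y$, then the group fixes a point of $\partial Y$ or preserves a flat subspace of $Y$.\begin{proof}[Proof of Theorem \ref{alternative}]
The case $c>0$ is covered by Corollary \ref{cor:spectrum}. If $c=0$, then $d(y,\gamma y)$ is sublinear in the word length, so the rate of escape vanishes. By Izeki's theorem, $\Gamma$ fixes a point of $\partial Y$ or preserves a flat. In the second case it fixes a point of that flat, because $\Gamma$ has Kazhdan's Property (T).
\end{proof}

For Theorem \ref{dimension}, we need the following facts on complete CAT(0) spaces. If $\dim Y<N$, then $H_N(U,V)=0$ for all open sets $V\subset U\subset Y$ \cite[Theorem A]{Kl}. Dimension does not increase on passing to convex subsets or to ultralimits, and $\dim(\R\times Z)\ge 1+\dim Z$; see \cite{Kl,CL}.

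\begin{lem}\label{qi}
If an orbit map $\Gamma\to Y$ into a complete CAT(0) space is a quasi-isometric embedding, then $\dim Y\ge\dim X$.
\end{lem}
\begin{proof}
Let $N=\dim X$. Let $E$ be $X$ itself in the Archimedean case, and an apartment containing $o$ otherwise. In both cases $E$ is a complete CAT(0) space homeomorphic to $\R^N$. Using a partition of unity and barycenters, we turn the orbit map into a continuous quasi-isometric embedding $f:E\to Y$. Let $U$ be the open $1$-neighborhood of $f(E)$. The same method gives a continuous map $\psi:U\to E$ such that $d(\psi(y),p)\le C$ whenever $d(y,f(p))<1$.

Let $B\subset E$ be a large closed ball centered at $o$, and let $V$ be the open $1$-neighborhood of $f(\partial B)$. Then $\psi(V)$ avoids $o$, and the composite map
$$(B,\partial B)\longrightarrow(U,V)\longrightarrow(E,E\smallsetminus\{o\})$$
is homotopic to the inclusion, along geodesics. So it is non-zero on $H_N$, and $H_N(U,V)\neq0$.
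\end{proof}

\begin{proof}[Proof of Theorem \ref{dimension}]
Suppose the theorem fails, and take a fixed point free action with $\dim Y$ minimal. Let $S$ be a finite generating set of $\Gamma$, and put $\delta(y)=\max_{s\in S}d(y,sy)>0$.

We first make a standard rescaling. For each $n$ there is a point $y_n$ such that $\delta\ge\delta(y_n)/2$ on the ball of radius $n\delta(y_n)$ about $y_n$. Indeed, otherwise we could build a Cauchy sequence converging to a zero of $\delta$. Replacing $Y$ by an ultralimit of the pointed spaces $(Y,d/\delta(y_n),y_n)$, we can assume that $\delta\ge1/2$ everywhere.

We claim that $\Gamma$ fixes no point of $\partial Y$. Otherwise, let $\rho$ be a ray towards such a point. The function $\delta$ is bounded along $\rho$, so $\Gamma$ acts on an ultralimit of the pointed spaces $(Y,\rho(n))$, still with $\delta\ge1/2$. The limit of $\rho$ is a line which is parallel to all its translates. Its parallel set $\R\times Z$ is therefore invariant, and $\Gamma$ acts on each factor. By Property (T), $\Gamma$ fixes some $t\in\R$. Then $\{t\}\times Z$ is a complete CAT(0) space of dimension less than $\dim Y$ on which $\Gamma$ has no fixed point. This contradicts minimality and proves the claim.

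By Theorem \ref{alternative}, we have $c>0$. So Corollary \ref{cor:spectrum} and Lemma \ref{qi} give $\dim Y\ge\dim X$, a contradiction.
\end{proof}

\end{document}
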